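# Sharp superdiffusivity for lattice models of colliding particles with stored momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the mean-square displacement $E(t)$ in the two models of Crane, Ledger and Tóth. In two dimensions with totally anisotropic initial data we prove their conjecture $E(t)\asymp t(\log t)^{2/3}$, identify the constant, and prove a central limit theorem. For all other drift-free data in two dimensions, where superdiffusivity was open, we show that the logarithmic exponent lies between $1/3$ and $2/3$. In one dimension we prove $E(t)\asymp t^{4/3}$. All bounds hold in the time domain.

## 1. Introduction

### The models

Each site of $\mathbb Z^d$ holds an arrow in $\{\pm e_1,\dots,\pm e_d\}$, and a walker holds one more in its hand. Seen from the walker, the state is $\omega=(\omega(x))_{x\in\mathbb Z^d\cup\{\star\}}$, where $v=\omega(\star)$ is the hand arrow. Initially the arrows are i.i.d., equal to each of $\pm e_j$ with probability $p_j/2$. Call this law $\mu$. We use three unitary operators on $L^2(\mu)$:

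* $T_e$ is composition with the shift $\omega(x)\mapsto\omega(x+e)$, which fixes the hand. It represents a step $e$.
* $T_v=\sum_e \mathbf 1_{\{v=e\}}T_e$ represents a step along the hand arrow.
* $\sigma$ is composition with the exchange of $\omega(\star)$ and $\omega(0)$.

Put $Q=(1+\sigma)/2$ and
$$G=T_v\sigma-1,\qquad \widetilde G=QT_vQ-1,\qquad U=\frac1{2d}\sum_e QT_eQ-1 .$$
For fixed $\varepsilon>0$, the models $\mathrm{M1}_\varepsilon$ and $\mathrm{M2}_\varepsilon$ of [1] are the stationary Markov processes $\eta_t$ with generators $L=G+\varepsilon U$ and $L=\widetilde G+\varepsilon U$. Let $X_t$ be the walker's position, $E(t)=\mathbb E|X_t|^2$, and $\widehat E(\lambda)=\int_0^\infty e^{-\lambda t}E(t)\,dt$.

### Previous results

To my knowledge, the best bounds for these models are those of Crane, Ledger and Tóth [1].

* For $d=1$: $\lambda^{-9/4}\lesssim\widehat E(\lambda)\lesssim\lambda^{-5/2}$. The order $t^{4/3}$ is given there only for the unperturbed generator $\widetilde G$.
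* For $d=2$ and $p=(1,0)$ or $(0,1)$: $\sqrt{\log(1/\lambda)}\lesssim\lambda^2\widehat E(\lambda)\lesssim\log(1/\lambda)$.
* For $d=2$ and $p_1p_2>0$: $1\lesssim\lambda^2\widehat E(\lambda)\lesssim\log(1/\lambda)$. Even a lower bound of order $\log\log(1/\lambda)$ was left open.
* For $d\ge3$: $E(t)\asymp t$.

In the two planar cases they conjectured $E(t)\asymp t(\log t)^{2/3}$ and $E(t)\asymp t(\log t)^{1/2}$ respectively.

The continuum analogue is the self-repelling Brownian polymer. For it, Tóth and Valkó [2] proved non-matching bounds, and Cannizzaro and Giles [3] treated weak coupling. Laws with exponent $2/3$ are known for the planar asymmetric exclusion process (Yau [4], Moulard [5]) and stochastic Burgers equation (Cannizzaro, Moulard and Toninelli [6]). These results do not cover the present models.

### New results

All three theorems hold for both models and every $\varepsilon>0$.

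**Theorem 1.** *Let $d=2$, $p=(1,0)$ and $c_\varepsilon=\big(9/(2\pi^2\varepsilon)\big)^{1/3}$.*

*(a) As $t\to\infty$,*
$$E(t)=(c_\varepsilon+o(1))\,t(\log t)^{2/3}.$$

*(b) As $t\to\infty$, the finite-dimensional distributions of*
$$u\mapsto\left(\frac{X_{ut}\cdot e_1}{\sqrt{c_\varepsilon t(\log t)^{2/3}}},\ \frac{X_{ut}\cdot e_2}{\sqrt{\varepsilon t/2}}\right)$$
*converge to those of standard planar Brownian motion.*

The case $p=(0,1)$ is symmetric.

**Theorem 2.** *Let $d=2$ and $p_1p_2>0$. For all large $t$,*
$$\frac{t(\log t)^{1/3}}{(\log\log t)^2}\lesssim E(t)\lesssim t(\log t)^{2/3}(\log\log t)^2 .$$

**Theorem 3.** *Let $d=1$. Then $E(t)\asymp t^{4/3}$ for all large $t$.*

Theorem 1 proves and sharpens the first half of the conjecture. Theorem 2 improves both known bounds in the other case, but **does not prove the conjectured exponent $1/2$**.

### Method

We work in the resolvent framework of [7]. In two dimensions we use polynomial test functions of growing degree whose Fourier variables lie on widely separated scales. On these functions the generator reduces to a three-term recursion.

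Ordering the scales is inspired by the scale-by-scale correctors of [8]. The use of a scale-dependent diffusivity solving an ODE follows [6]. The cancellation in Lemma 7 extends one used for linear test functions in [2]; a related cancellation appears in [3]. In one dimension we compare resolvents with those of a solvable model, as Quastel and Valkó [9] did for exclusion processes.

## 2. Resolvent preliminaries

Implicit constants may depend on $\varepsilon$ and $p$, and $\lambda>0$ is small.

We allow a parameter $\theta\in\mathbb R^d$ and replace $T_e$ by $e^{i\theta\cdot e}T_e$ everywhere, including in $T_v$, $L$ and the norms below. Then
$$e^{tL}h(\omega)=\mathbb E_\omega[e^{i\theta\cdot X_t}h(\eta_t)].$$
Only Theorem 1(b) needs $\theta\ne0$.

Write $T_j=T_{e_j}$, $\partial_j=(T_j-T_j^{-1})/2$, $\Delta_j=T_j+T_j^{-1}-2$ and $\Delta=\sum_j\Delta_j$. These operators commute with functions of $v$. With $\|\cdot\|$ the $L^2$ norm, put
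$$\|f\|_1^2=\lambda\|f\|^2+\sum_j\|(T_j-1)f\|^2+\|(\sigma-1)f\|^2,$$
and let $\|\cdot\|_{-1}$ be the dual norm. Then
$$\|(\sigma-1)h\|_{-1},\ \ \|(T_e-1)h\|_{-1},\ \ \|\partial_jh\|_{-1},\ \ \|\sqrt\lambda\, h\|_{-1}\ \le\ \|h\|. \tag{1}$$

The operator $-L$ is a positive combination of operators $1-W$, where $W$ is one of $T,\sigma T,T\sigma,\sigma T\sigma$ and $T$ is $T_e$ or $T_v$. Both $W=T_e$ and $W=T_e\sigma$ occur. Since $\operatorname{Re}\langle f,(1-W)f\rangle=\frac12\|(W-1)f\|^2$, the triangle inequality gives
$$\operatorname{Re}\langle f,(\lambda-L)f\rangle\asymp\|f\|_1^2. \tag{2}$$
Let $R=(\lambda-L)^{-1}$ and
$$q(h)^2=\operatorname{Re}\langle h,Rh\rangle=\operatorname{Re}\langle Rh,(\lambda-L)Rh\rangle .$$
Then $q$ is a norm, and (2) gives
$$q(h)\asymp\|Rh\|_1\lesssim\|h\|_{-1}. \tag{3}$$

The drift of the walker is $\phi=v$ in $\mathrm{M1}_\varepsilon$ and $\phi=Qv$ in $\mathrm{M2}_\varepsilon$. By (1), the functions $\phi_j$, $v_j$ and $\omega(0)_j$ differ by $O(1)$ in $\|\cdot\|_{-1}$.

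Now take $\theta=0$ and let $V(t)=\mathbb E|\int_0^t\phi(\eta_s)ds|^2$. The martingale $X_t-\int_0^t\phi(\eta_s)ds$ has second moment $(1+\varepsilon)t$, so
$$\big|\sqrt{E(t)}-\sqrt{V(t)}\big|\le\sqrt{(1+\varepsilon)t}. \tag{4}$$
Stationarity gives $\lambda^2\widehat V(\lambda)=2\sum_jq(\phi_j)^2$. By Minkowski's inequality,
$$\big(\lambda^2\widehat E(\lambda)\big)^{1/2}=\Big(2\sum_jq(\phi_j)^2\Big)^{1/2}+O(1). \tag{5}$$
Finally, $X$ has stationary increments, so $\sqrt E$ is subadditive. Averaging $E(t)\le 2E(s)+2E(t-s)$ over $s\in[0,t]$ gives
$$E(t)\le\frac4t\int_0^tE(s)\,ds\lesssim t^{-1}\widehat E(1/t). \tag{6}$$

## 3. One dimension

The following lemma is stated in [1], with a reference to [10]. We include a proof, whose first half is a Ray–Knight argument in the manner of [10].

**Lemma 4.** *For $d=1$ and generator $\widetilde G$, we have $E(t)\asymp t^{4/3}$ for $t\geq1$.*

*Proof.* It suffices to show $\mathbb EY_n^2\asymp n^{4/3}$ for the jump chain $Y$. At each step the walker picks one of the two arrows at its position uniformly, leaves the other behind, and carries the chosen arrow one step in its direction.

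*Upper bound.* Give each site its own sequence of fair coins for these choices. At a site $x\ge1$, the first arrival is from the left, and each later arrival is from the side of the last exit. Arrivals from the left carry $+$ and arrivals from the right carry $-$. So the history of $x$ is determined by its initial arrow $\omega(x)$ and its own coins, and can be defined for infinitely many visits.

Let $a_{x,m}$ be the arrow left at $x$ at the $m$-th exit to the right. Starting from the pair $\{+,-\}$, the walker exits right leaving $-$ with probability $1/2$. Otherwise it exits left, returns, and exits right leaving $+$. After any right exit, the next pair is $\{+,-\}$, or it is $\{-,-\}$ followed by $\{+,-\}$. Hence for $m\ge2$, $a_{x,m}$ is a fair sign independent of $\omega(x)$. Also, $a_{x,1}$ is $+$ if $\omega(x)=+$, and is fair otherwise.

Let $\tau_r$ be the hitting time of $r\ge1$. On $\{\tau_r<\infty\}$, let $N_x$ count the steps $x\to x+1$ up to time $\tau_r$, for $0\le x<r$. This edge is crossed $2N_x-1$ times, and every crossing transfers one unit of momentum from $x$ to $x+1$. Therefore
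$$N_{r-1}=1,\qquad N_{x-1}=N_x+\tfrac12\big(a_{x,N_x}-\omega(x)\big)\quad(1\le x<r).$$
Use this recursion to define $N$ on the whole probability space. Read from right to left, $N_x-\frac12$ has the law of the absolute value of a lazy simple random walk on $\mathbb Z+\frac12$.

Let $b=\lceil Cn^{2/3}\rceil$ with $C$ large. By symmetry and the central limit theorem, from any starting point the sum of $b$ consecutive terms exceeds $n$ with probability at least some $c>0$. Since $\tau_r\ge\sum_xN_x$,
$$\mathbb P(\tau_r\le n)\le(1-c)^{\lfloor r/b\rfloor}.$$
By reflection symmetry, $\mathbb E\max_{m\le n}Y_m^2\lesssim n^{4/3}$.

*Lower bound.* The product law with mean arrow $\rho$ is also stationary, so under it $Y_n$ has mean $\rho n$. Differentiating at $\rho=0$ gives
$$n=\mathbb E\Big[Y_n\sum_{x\in[-n,n]\cup\{\star\}}\omega(x)\Big]=\mathbb E[Y_nS_n].$$
Here $S_n$ is the sum of the initial arrows in the hand and at the sites visited by time $n$. Unvisited arrows drop out because they are conditionally centred.

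The process $S_n$ is a martingale, and $\mathbb ES_n^2$ is one plus the expected number of visited sites. Thus $\mathbb ES_n^2\lesssim n^{2/3}$, and Cauchy–Schwarz gives $\mathbb EY_n^2\gtrsim n^{4/3}$. ∎

**Proof of Theorem 3.** In one dimension $\|(T_v-1)f\|=\|(T_1-1)f\|$. Hence (2), (3) and (5) also hold for $\widetilde G$ and its resolvent $\widetilde R$. Lemma 4 gives $\|\widetilde Rv\|_1^2\asymp\lambda^{-1/3}$.

Expand $L$ and $\widetilde G$ as polynomials in $\sigma-1$, $T_e-1$ and $T_v-1$. By (1), any term with at least two factors is bounded from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$. The linear term $T_v-1$ cancels in $L-\widetilde G$. The remaining linear terms are multiples of
$$\sigma-1=-\tfrac12(\sigma-1)^2\qquad\text{and}\qquad\Delta=-(T_1^{-1}-1)(T_1-1).$$
Therefore $\|(L-\widetilde G)f\|_{-1}\lesssim\|f\|_1$.

The identities $R-\widetilde R=R(L-\widetilde G)\widetilde R=\widetilde R(L-\widetilde G)R$ and (3) now give $\|Rv\|_1\asymp\|\widetilde Rv\|_1$. By (5), $\widehat E(\lambda)\asymp\lambda^{-7/3}$. By (6), $E(t)\lesssim t^{4/3}$.

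For large $t$, subadditivity then yields $\sqrt{E(s)}\le (s/t)\sqrt{E(t)}+Ct^{2/3}$ for all $s\ge 0$. With $\lambda=1/(Kt)$ we obtain
$$c(Kt)^{4/3}\le\lambda\widehat E(\lambda)\le4K^2E(t)+2C^2t^{4/3}.$$
A large fixed $K$ gives $E(t)\gtrsim t^{4/3}$. ∎

## 4. Scale-separated test functions

From now on $d=2$ and $|\theta|\le C_0\sqrt\lambda$, where constants may depend on $C_0$. Put
$$\kappa=\varepsilon/4,\qquad \ell=\tfrac12\log(1/\lambda),\qquad g=(\log\ell)^2,\qquad\delta=e^{-g}.$$
A quantity is *negligible* if it is $O(\ell^{-K})$ for every $K$. In particular, $\ell^C\delta^c$ is negligible for all $C,c>0$.

Let $B=\operatorname{diag}(\sqrt{p_1},\sqrt{p_2})$ and $\xi_j(x)=\omega(x)_j/\sqrt{p_j}$, with $\xi_j=0$ if $p_j=0$. The nonzero $\xi_j(x)$ are centred and orthonormal, and $\xi_1(x)\xi_2(x)=0$.

### 4.1 Kernels

Let $dk$ be normalised Lebesgue measure on $[-\pi,\pi]^2$. A *kernel of order $n$* is a square-integrable function $\chi(k_1,\dots,k_n)$ with values in $(\mathbb C^2)^{\otimes n}$. Set $\check\chi(x)=\int\chi(k)e^{-i\sum k_m\cdot x_m}dk$ and
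$$I(\chi)=\sum_{\substack{x_1,\dots,x_n\in\mathbb Z^2\\ \text{distinct}}}\ \sum_{j_1,\dots,j_n}\check\chi_{j_1\dots j_n}(x_1,\dots,x_n)\,\xi_{j_1}(x_1)\cdots\xi_{j_n}(x_n).$$
For $n=0$, $I$ is the identity on constants. We extend $I$ additively to families of kernels of different orders.

Permuting the pairs $(k_m,j_m)$ does not change $I(\chi)$. Also,
$$T_eI(\chi)=I(e^{ie\cdot P_n}\chi),\qquad P_n=\theta+k_1+\dots+k_n .$$

Let $N(\chi)$ be the largest number of permutations that map a given point of $\{\chi\ne0\}$ into this set. Dropping the distinctness restriction gives $\|I(\chi)\|^2\le\sum_\tau\langle\chi,\tau\chi\rangle$, where $\tau$ runs over permutations. Using $2|ab|\le |a|^2+|b|^2$, we get
$$\|I(\chi)\|^2\le N(\chi)\|\chi\|^2. \tag{7}$$

Put $\|h\|_*^2=\langle h,(\lambda-\Delta)^{-1}h\rangle$, so that $\|h\|_{-1}\le\|h\|_*$. Different orders are orthogonal both for $\|\cdot\|$ and for $\|\cdot\|_*$. For every kernel below, $P_n\in[-4,4]^2$ on its support, so (7) gives
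$$\|I(\chi)\|_*^2\lesssim N(\chi)\int\frac{|\chi|^2}{\lambda+|P_n|^2}\,dk. \tag{8}$$

The next lemma converts certain $L^2$ errors into $\|\cdot\|_{-1}$ errors.

**Lemma 5.** *Let $h$ lie in the closed span of the functions that depend only on the hand and at most $\ell$ sites. If $h$ has conditional mean zero given the site arrows, then $\|h\|_{-1}\lesssim\ell\|h\|$.*

*Proof.* Take the orthogonal Hoeffding decomposition $f=\sum_Af_A$ over finite $A\subset\mathbb Z^2$. Here $f_A$ depends on the hand and the sites of $A$, and is centred in each site of $A$.

For $A\neq\emptyset$, the function $u(x)=\|f_{A+x}\|$ satisfies
$$|u(x+e)-u(x)|\le\|((T_e-1)f)_{A+x+e}\|.$$
Fourier inversion and Cauchy–Schwarz give $\sup u^2\lesssim\ell\,(\lambda\sum u^2+\sum|\nabla u|^2)$. Exactly $|A|$ translates of $A$ contain $0$. Summing over translation classes,
$$\sum_{A\ni0,\ |A|\le\ell+1}\|f_A\|^2\lesssim\ell^2\|f\|_1^2.$$
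The function $\sigma h$ has only components of this kind, so $\|\sigma h\|_{-1}\lesssim\ell\|h\|$. Now use (1). ∎

### 4.2 The action of the generator

Define the *scale* of $k$ by $s(k)=-\log|k|$ if $p=(1,0)$, and by $s(k)=-\log|Bk|$ if $p_1p_2>0$. Write $s_m=s(k_m)$ for $m\ge1$, and set $s_0=\ell$, $k_0=\theta$. Let
$$\Sigma_n=\{(k_1,\dots,k_n):\ g\le s_m\le s_{m-1}-g\text{ for }1\le m\le n\}.$$
This set is empty for $n>\ell$. Kernels supported in it have $N\le1$, and on it
$$\sqrt\lambda+|k_{n-1}|+|P_n-k_n|\lesssim\delta|k_n|,\qquad|k_n|\lesssim\delta. \tag{9}$$

Call a family $\psi=(\psi_n)_{n\ge1}$ *admissible* if $\psi_n$ vanishes outside $\Sigma_n$ and $\sum_n\||k_n|\psi_n\|^2\le\ell^2$. Define kernels of orders $n+1$ and $n-1$ by
$$A_+\psi_n=\psi_n\otimes iBk_n,\qquad A_-\psi_n=\Big(\int\psi_n\,dk_n\Big)\cdot iBk_{n-1}.$$
The first is constant in $k_{n+1}$. In the second, the dot is bilinear contraction with the last index. Put $w_n=\||Bk_n|\psi_n\|^2$.

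**Lemma 6.** *For every admissible $\psi$ there is $f\in L^2(\mu)$ such that $\sqrt\lambda\|f\|$ is negligible,*
$$\|f\|_1^2\lesssim1+\sum_n\||k_n|\psi_n\|^2,\qquad\mathbb E[\phi f]=B\int\psi_1\,dk,$$
*and*
$$\Big\|(\lambda-L)f-\sum_{n\ge1}I\big(\kappa|k_n|^2\psi_n-A_+\psi_n-A_-\psi_n\big)\Big\|_{-1}^2\lesssim1+\sum_nw_n. \tag{10}$$

*Proof.* **Construction.** For a kernel $\chi$ of order $n$, define $a_j\chi$ by setting the $m$-th index equal to $j$, integrating over $k_m$, and summing over $m\le n$. Let $\mathbb E_0$ denote averaging over $\omega(0)$. From the definition of $I$,
$$I(\chi)=\mathbb E_0I(\chi)+\sum_j\xi_j(0)\,\mathbb E_0I(a_j\chi),\qquad\xi_j(0)\,\mathbb E_0I(\chi)=I(\chi\otimes e_j). \tag{11}$$
If $\chi$ is supported in $\Sigma_n$, Cauchy–Schwarz gives
$$\Big\|\int\chi\,dk_m\Big\|\lesssim\sqrt\ell\,\big\||k_m|\chi\big\|. \tag{12}$$
Each such integrated kernel has $N\le1$ and total momentum $O(\delta)$.

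Set
$$F_j=I(a_j\psi),\qquad f=I(\psi)+\sum_j\xi_j(\star)F_j .$$
This is the sum defining $I(\psi)$, extended to distinct points of $\mathbb Z^2\cup\{\star\}$ with $\star$ placed at position $0$. Hence $\sigma f=f$, and so $\mathbb E[\phi f]=\mathbb E[vf]=B\int\psi_1$.

By (12), $\|F_j\|\le\ell^C$ and $\|(T_e-1)F_j\|$ is negligible. Together with (9), this shows that $\sqrt\lambda\|f\|$ and $\|\Delta f\|$ are negligible, and that
$$\|(T_j-1)f\|^2\lesssim1+\sum_n\|(k_n\cdot e_j)\psi_n\|^2. \tag{13}$$
This proves everything except (10). Note that when $p_j>0$, the right side of (13) is $O(1+\sum w_n)$.

Write $\approx$ for equality up to an error allowed in (10).

**Reduction.** Since $\sigma f=f$, the function $Lf$ equals $(T_v-1)f+\kappa Q\Delta f$ in the first model and $Q(T_v-1)f+\kappa Q\Delta f$ in the second. By (1) and (13), we may drop $Q$ in both. Next,
$$T_v-1=\sum_j\big(v_j\partial_j+\tfrac12v_j^2\Delta_j\big),$$
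and $v_j^2\Delta_jf=-(T_j^{-1}-1)v_j^2(T_j-1)f\approx0$. Also $\lambda f\approx0$. Using $\xi_1(\star)\xi_2(\star)=0$, we obtain
$$(\lambda-L)f\approx-\kappa\Delta f-\sum_j\sqrt{p_j}\,\xi_j(\star)\,\partial_jI(\psi)-\sum_j\sqrt{p_j}\,\xi_j(\star)^2\,\partial_jF_j .$$
We treat the three terms in turn.

**First term.** Lemma 5 gives $\xi_j(\star)\Delta F_j\approx0$. On $\Sigma_n$ the symbol of $-\Delta$ is $|k_n|^2(1+O(\delta))$. By (8), $-\Delta f\approx\sum_nI(|k_n|^2\psi_n)$.

**Second term.** Let $\chi^j_n=i\sqrt{p_j}(k_n\cdot e_j)\psi_n$. By (9), (11) and (12), the difference $\sqrt{p_j}\,\partial_jI(\psi)-\mathbb E_0I(\chi^j)$ is negligible in $L^2$. Lemma 5 and (11) then give
$$\sum_j\sqrt{p_j}\,\xi_j(\star)\partial_jI(\psi)\approx\sum_j\xi_j(\star)\mathbb E_0I(\chi^j)=\sigma I(A_+\psi).$$
The middle expression has squared $L^2$ norm at most $\sum w_n$. By (1), $\sigma I(A_+\psi)\approx I(A_+\psi)$.

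**Third term.** By Lemma 5 we may replace $\xi_j(\star)^2$ by $1$. Consider the parts of $F_j$ in which a variable $k_m$ with $m<n$ has been integrated out of $\psi_n$. They are negligible in $L^2$ by (12), because $|k_m|\lesssim\delta|k_n|$. By (1) they can be discarded.

On the part with $m=n$, the symbol of $\partial_j$ is
$$i\sin(P_{n-1}\cdot e_j)=ik_{n-1}\cdot e_j+O(\delta|P_{n-1}|).$$
By (8) and (12), $\sum_j\sqrt{p_j}\,\partial_jF_j\approx I(A_-\psi)$. This proves (10). ∎

### 4.3 Product kernels

Fix $b_0=Be_j$ for some $j$, and put $b_m=iBk_m$ for $m\ge1$. Given matrix-valued functions $M_1,M_2,\dots$, define
$$\psi_n=\mathbf 1_{\Sigma_n}\,M_1(k_1)b_0\otimes\cdots\otimes M_n(k_n)b_{n-1}. \tag{14}$$
Also set $\psi_0=1$, $A_+\psi_0=b_0$ and $w_0=|b_0|^2$. Thus $I(A_+\psi_0)=\omega(0)_j$.

Call $M$ *longitudinal* if:

* $M(-k)=M(k)$;
* the tensor $M(k)b\otimes Bk$ is symmetric for every $b$ in the range of $B$;
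* $|M(k)|+|k||\nabla M(k)|\lesssim\ell|k|^{-2}$ for $1\le s(k)\le\ell$.

The next lemma controls the part of $A_+\psi_n$ that violates the ordering of scales.

**Lemma 7.** *Suppose the family (14) is admissible. If $n=0$, or if $M_n$ is longitudinal, then, uniformly in $n$,*
$$\big\|I(\mathbf 1_{\Sigma_{n+1}^c}A_+\psi_n)\big\|_*^2\lesssim g\,w_n+\text{negligible}.$$

*Proof.* Write $k=k_n$ and $k'=k_{n+1}$. The relevant values of $k'$ are those with $s(k')<g$ or $s(k')>s_n-g$. For $n=0$, the integral of $(\lambda+|\theta+k'|^2)^{-1}$ over this set is $O(g)$, and (8) applies.

For $n\ge1$, we split the set into three parts and apply (8) to each.

*Part 1: $|k'|\le\sqrt\delta|k|$.* Here $N\le n+1$ and $|P_{n+1}|\asymp|k|$, so $\int|P_{n+1}|^{-2}dk'\lesssim\delta$. The contribution is negligible.

On the other two parts, $k$ and $k'$ are both larger than all earlier variables, so $N\le2$.

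*Part 2: $\mathcal N=\{|k+k'|\le\sqrt\delta(|k|+|k'|)\}$.* The kernel is $\mathbf 1_{\mathcal N}\,\psi_{n-1}\otimes H(k)$, where
$$H(k)=\mathbf 1_{\{g\le s(k)\le s_{n-1}-g\}}\,M_n(k)b_{n-1}\otimes iBk .$$
The tensor $H(k)$ is symmetric and odd in $k$, and $\mathcal N$ is symmetric in $k,k'$. So, without changing $I$, we may replace $H(k)$ by
$$\tfrac12\big(H(k)+H(k')\big)=\tfrac12\big(H(k)-H(-k')\big).$$
On $\mathcal N$ this difference vanishes unless $1\le s(k)\le\ell$. It is $O(\ell\sqrt\delta\,|b_{n-1}|/|k|)$, except when $s(k)$ is within $O(\sqrt\delta)$ of $g$ or of $s_{n-1}-g$. In that case it is $O(\ell|b_{n-1}|/|k|)$.

Integrate first in $k'$, using $\int(\lambda+|P_{n+1}|^2)^{-1}dk'\lesssim\ell$, and then in $k$. The result is $O(\ell^4\sqrt\delta\,w_{n-1})$, which is negligible.

*Part 3: the rest.* By (9), $|P_{n+1}|\asymp|k+k'|\ge\sqrt\delta|k|$. If $s(k')>s_n-g$, then $|k+k'|\lesssim|k|/\delta$. Otherwise $s(k')<g$ and $|k+k'|\asymp|k'|\gtrsim\delta$. In both cases $\int|P_{n+1}|^{-2}dk'\lesssim g$. The contribution is $O(gw_n)$. ∎

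In both applications we choose a function $D(s)=cs^\gamma$ with $0<\gamma<1$. For $s\ge g$ put $\widetilde D(s)=(D(s-g)-D(g))_+$. By concavity,
$$0\le D(s)-\widetilde D(s)\le2D(g). \tag{15}$$
We say that $M$ has *shell integral* $D'$ if
$$\int_{a\le s(k)\le b}M(k)\,dk=(D(b)-D(a))\,\mathrm{Id}\qquad\text{for } g\le a\le b .$$
If $n\ge1$ and $M_{n+1}$ has this property, then (14) gives
$$A_-\psi_{n+1}=-\widetilde D(s_n)|Bk_n|^2\psi_n. \tag{16}$$

## 5. Proof of Theorem 1

Let $p=(1,0)$ and $b_0=e_1$. In (14), take every $M_n$ to be the scalar
$$M(k)=\frac1{D(s(k))(k\cdot e_1)^2+\kappa(k\cdot e_2)^2},\qquad D(s)=\Big(\frac{3s}{4\pi\sqrt\kappa}\Big)^{2/3}.$$
This $M$ is longitudinal, since $B$ has rank one.

In polar coordinates, $dk=|k|^2ds\,d\vartheta/(4\pi^2)$. We have
$$\frac1{4\pi^2}\int_0^{2\pi}\frac{d\vartheta}{D\cos^2\vartheta+\kappa\sin^2\vartheta}=\frac1{2\pi\sqrt{\kappa D}}=D'(s),$$
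$$\frac1{4\pi^2}\int_0^{2\pi}\frac{\cos^2\vartheta\,d\vartheta}{(D\cos^2\vartheta+\kappa\sin^2\vartheta)^2}=\frac{D'(s)}{2D(s)}=\frac1{3s}.$$
The first identity says that $M$ has shell integral $D'$. The second gives
$$w_n\le\int_{\ell>s_1>\dots>s_n>1}\prod_{m=1}^n\frac{ds_m}{3s_m}=\frac{(\frac13\log\ell)^n}{n!},\qquad\text{so}\qquad\sum_{n\ge0}w_n\le\ell^{1/3}. \tag{17}$$
Since $M\lesssim|k|^{-2}$, we also have $\||k_n|\psi_n\|^2\lesssim\ell w_{n-1}$. Hence $\psi$ is admissible.

We have $\mathbf 1_{\Sigma_n}A_+\psi_{n-1}=\psi_n/M(k_n)$. Together with (16), this gives, for $n\ge1$,
$$\kappa|k_n|^2\psi_n-A_+\psi_{n-1}-A_-\psi_{n+1}=\big(\kappa+\widetilde D(s_n)-D(s_n)\big)|Bk_n|^2\psi_n-\mathbf 1_{\Sigma_n^c}A_+\psi_{n-1}.$$
By (8), (15) and Lemma 7, the image of the right side under $I$ has squared $\|\cdot\|_*$ norm $O(g^2(w_n+w_{n-1}))$, up to a negligible term.

Let $f$ be given by Lemma 6. The only terms of (10) not yet accounted for are $I(A_+\psi_0)=\omega(0)_1$ and $A_-\psi_1=i\theta_1\widetilde D(\ell)$. Summing over $n$ and using (17), we obtain
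$$(\lambda-L)f=\phi_1-i\theta_1\widetilde D(\ell)+r,\qquad\|r\|_{-1}\lesssim g\,\ell^{1/6},\qquad\mathbb E[\phi_1f]=\widetilde D(\ell). \tag{18}$$

### Part (a)

Take $\theta=0$ and let $x=q((\lambda-L)f)$. Then $x\asymp\|f\|_1$, and (18) gives $x^2=\widetilde D(\ell)+\operatorname{Re}\langle f,r\rangle$. Hence
$$\big|x-\widetilde D(\ell)^{1/2}\big|\lesssim\|r\|_{-1}.$$
By (3), we also have $|q(\phi_1)-x|\le q(r)\lesssim\|r\|_{-1}$. Since $\phi_2=0$, (5) and (15) yield
$$\lambda^2\widehat E(\lambda)=2D(\ell)+O(g\ell^{1/2})=c_\varepsilon\big(\log\tfrac1\lambda\big)^{2/3}+O(g\ell^{1/2}).$$

Karamata's Tauberian theorem, applied to the nonnegative function $E$, gives
$$\int_0^tE(s)\,ds\sim\tfrac12c_\varepsilon t^2(\log t)^{2/3}.$$
By (6), and the trivial bound for bounded times,
$$E(s)\lesssim s\,(\log(2+s))^{2/3}\qquad\text{for all }s\ge0. \tag{19}$$
By (19) and the subadditivity of $\sqrt E$, the functions
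$$h_t(u)=\Big(\frac{E(ut)}{t(\log t)^{2/3}}\Big)^{1/2}$$
are bounded and equicontinuous on $[0,2]$. Every subsequential limit $h$ satisfies $\int_0^uh^2=c_\varepsilon u^2/2$, so $h(1)^2=c_\varepsilon$. This proves (a).

### Part (b)

Fix $\alpha\in\mathbb R^2$ and $z>0$, and take
$$\lambda=\frac zt,\qquad\theta=\Big(\frac{\alpha_1}{\sqrt{c_\varepsilon t(\log t)^{2/3}}},\ \frac{\alpha_2}{\sqrt{\varepsilon t/2}}\Big).$$
Then $|\theta|\lesssim\sqrt\lambda$. Uniformly in $\omega$,
$$(\lambda-L)1=\lambda-i\theta_1\phi_1+\kappa\theta_2^2+O(\theta_1^2+\theta_2^4).$$
Moreover $t\,(\theta_1^2\widetilde D(\ell)+\kappa\theta_2^2)\to|\alpha|^2/2$. So (18) gives
$$(\lambda-L)(1+i\theta_1f)=\frac{z+|\alpha|^2/2}{t}+r'+i\theta_1r,\qquad\|r'\|=o(1/t).$$

Apply $R$ to this identity. We have $\|Rr'\|\le\|r'\|/\lambda\to0$. By (3),
$$\|\theta_1Rr\|\lesssim|\theta_1|\lambda^{-1/2}g\ell^{1/6}\lesssim g\ell^{-1/6}\to0.$$
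By Lemma 6, $\|\theta_1f\|\to0$. Therefore, with $\Phi_t(u)(\omega)=\mathbb E_\omega e^{i\theta\cdot X_{ut}}$,
$$\int_0^\infty e^{-zu}\Phi_t(u)\,du=t^{-1}R1\longrightarrow\frac1{z+|\alpha|^2/2}\qquad\text{in }L^2(\mu).$$

The functions $e^{-zu}$ span a dense subspace of $L^1(0,\infty)$, and $|\Phi_t|\le1$. Hence $\int h\,\Phi_t\,du\to\int h(u)e^{-u|\alpha|^2/2}du$ in $L^2(\mu)$ for every $h\in L^1$.

The vertical coordinate of $X$ is a simple random walk with variance $\varepsilon t/2$. With (19), this gives $\|\Phi_t(u)-\Phi_t(u')\|^2\lesssim|u-u'|$ for $|u-u'|\le1$. Taking $h$ to be an approximate identity, we get
$$\Phi_t(u)\to e^{-u|\alpha|^2/2}\quad\text{in }L^2(\mu),\text{ for every }u\geq 0.$$
The limit does not depend on $\omega$. So the Markov property and stationarity give convergence of the joint characteristic function of finitely many consecutive increments. This proves (b). ∎

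## 6. Proof of Theorem 2

Let $p_1p_2>0$ and $\theta=0$. Now $|Bk|\asymp|k|$, and scalar matrices are no longer longitudinal. We therefore alternate between two matrices.

Write $y=Bk=e^{-s}(\cos\vartheta,\sin\vartheta)$. Then
$$dk=\beta|y|^2\,ds\,\frac{d\vartheta}{2\pi},\qquad \beta=\frac1{2\pi\sqrt{p_1p_2}}.$$
Put
$$D(s)=\sqrt\beta\,s^{1/3},\qquad M^\circ(k)=\frac{\mathrm{Id}}{D(s)|y|^2},\qquad M^\parallel(k)=\frac{2D'(s)}\beta\,\frac{yy^{\mathsf T}}{|y|^4}.$$
The matrix $M^\parallel$ is longitudinal and has shell integral $D'$. For any vector $b$, integrating $|y|^2|M(k)b|^2dk$ over $\vartheta$ gives
$$s^{-2/3}|b|^2ds\quad\text{for }M^\circ,\qquad\qquad\tfrac29s^{-4/3}|b|^2ds\quad\text{for }M^\parallel .$$

Let the sequence $M_n$ in (14) alternate between $M^\circ$ and $M^\parallel$, and put $W=\sum_{n\ge0}w_n$. Enlarge $\Sigma_n$ to $\{\ell>s_1>\dots>s_n>1\}$ in the resulting integrals. Then $W\le W^\circ(\ell)$ if $M_1=M^\circ$, and $W\le W^\parallel(\ell)$ if $M_1=M^\parallel$, where $(W^\circ,W^\parallel)$ is the minimal nonnegative solution of
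$$W^\circ(s)=1+\int_1^su^{-2/3}W^\parallel(u)\,du,\qquad W^\parallel(s)=1+\frac29\int_1^su^{-4/3}W^\circ(u)\,du .$$
The pair $(\frac32s^{2/3},\,s^{1/3})$ is a supersolution. Hence
$$W\le\tfrac32\ell^{2/3}\ \text{ if }M_1=M^\circ,\qquad W\le\ell^{1/3}\ \text{ if }M_1=M^\parallel. \tag{20}$$
In both cases $\psi$ is admissible.

Apply Lemma 6 only to the subfamily of those $\psi_n$ with $M_n=M^\parallel$, and call the resulting function $f$. Then $\|f\|_1^2\lesssim1+W$. By (8), the terms $\kappa|k_n|^2\psi_n$ in (10) have total squared $\|\cdot\|_*$ norm $O(W)$.

For each $n$ with $M_n=M^\circ$, (14) and (16) give
$$A_+\psi_{n-1}+A_-\psi_{n+1}=\big(D(s_n)-\widetilde D(s_n)\big)|Bk_n|^2\psi_n+\mathbf 1_{\Sigma_n^c}A_+\psi_{n-1}.$$
For these $n$, either $n=1$ or $M_{n-1}$ is longitudinal. Since $D(g)^2\lesssim g$, (8), (15) and Lemma 7 give
$$\Big\|\sum_{n:\,M_n=M^\circ}I(A_+\psi_{n-1}+A_-\psi_{n+1})\Big\|_*^2\lesssim 1+gW. \tag{21}$$

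**Upper bound.** Take $M_1=M^\circ$ and $b_0=Be_j$, so that $f$ is built from the even orders $n\geq2$. The sum in (21) consists of all the $A_\pm$ terms of (10), together with $I(A_+\psi_0)=\omega(0)_j$. By (20),
$$\|(\lambda-L)f-\phi_j\|_{-1}^2+\|f\|_1^2\lesssim g\ell^{2/3}.$$
By (3), $q(\phi_j)^2\lesssim g\ell^{2/3}$ for $j=1,2$. Then (5) and (6) give the upper bound of Theorem 2.

**Lower bound.** Take $M_1=M^\parallel$ and $b_0=Be_1$, so that $f$ is built from the odd orders. Since $\theta=0$, we have $A_-\psi_1=0$. The sum in (21) consists of all the remaining $A_\pm$ terms of (10). Thus
$$\|(\lambda-L)f\|_{-1}^2+\|f\|_1^2\lesssim g\ell^{1/3},\qquad\mathbb E[\phi_1f]=p_1\widetilde D(\ell)\asymp\ell^{1/3}.$$
Cauchy–Schwarz for the nonnegative form $-(L+L^*)$, together with (2), gives $\|(L+L^*)f\|_{-1}\lesssim\|f\|_1$. Therefore
$$\|L^*f\|_{-1}^2\lesssim g\ell^{1/3}. \tag{22}$$

Given a large $t$, choose $\lambda=1/(t\log t)$, so that $\ell\asymp\log t$. Let $u_s=\int_0^se^{s'L}\phi_1\,ds'$. It solves $\dot u_s=\phi_1+Lu_s$, so for every $s\geq 0$,
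$$\|u_s\|^2+2\int_0^s\langle u_{s'},-Lu_{s'}\rangle\,ds'=2\int_0^s\langle\phi_1,u_{s'}\rangle\,ds'\le V(s).$$
By (4) and the upper bound just proved, $V(s)\lesssim t\log t=1/\lambda$ for $s\le t$. Using (2) and (4), we get
$$\|u_t\|\lesssim\lambda^{-1/2},\qquad\int_0^t\|u_s\|_1^2\,ds\lesssim t+E(t). \tag{23}$$

Now test the equation for $u$ against $f$:
$$t\langle\phi_1,f\rangle=\langle u_t,f\rangle-\int_0^t\langle u_s,L^*f\rangle\,ds .$$
The first term on the right is $O\big(t\log t\cdot\sqrt\lambda\|f\|\big)$. This is $o(t)$, because $\sqrt\lambda\|f\|$ is negligible. Bounding the second term by (22) and (23), we obtain
$$t\,\ell^{1/3}\lesssim\big(g\ell^{1/3}\big)^{1/2}\big(t\,(t+E(t))\big)^{1/2}.$$
Hence $t+E(t)\gtrsim t\,\ell^{1/3}/g$. Since $\ell^{1/3}/g\to\infty$, this is the lower bound of Theorem 2. ∎

## References

1. E. Crane, S. Ledger, B. Tóth, *Diffusion and superdiffusion in lattice models for colliding particles with stored momentum*, arXiv:1809.03257.
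2. B. Tóth, B. Valkó, *Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in d = 2*, J. Stat. Phys. 147 (2012); arXiv:1012.5698.
3. G. Cannizzaro, H. Giles, *An invariance principle for the 2d weakly self-repelling Brownian polymer*, arXiv:2403.06730.
4. H.-T. Yau, *$(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process*, Ann. of Math. 159 (2004).
5. Q. Moulard, *Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process*, arXiv:2610.18847.
6. G. Cannizzaro, Q. Moulard, F. Toninelli, *Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension*, arXiv:2501.00344.
7. C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau, *Superdiffusivity of asymmetric exclusion process in dimensions one and two*, Comm. Math. Phys. 244 (2004).
8. G. Chatzigeorgiou, P. Morfe, F. Otto, L. Wang, *The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off*, arXiv:2212.14244.
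9. J. Quastel, B. Valkó, *$t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\mathbb Z$*, Comm. Math. Phys. 273 (2007).
10. B. Tóth, *The "true" self-avoiding walk with bond repulsion on $\mathbb Z$: limit theorems*, Ann. Probab. 23 (1995).
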